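\documentclass[reqno,a4paper,12pt]{amsart}

\usepackage{amsmath,amsfonts,amssymb}
\usepackage{dsfont}

\numberwithin{equation}{section}

\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}
\newcommand\G{\mathbf{G}}
\newcommand\lam{\lambda}
\newcommand\Lam{\Lambda}
\newcommand\Om{\Omega}
\newcommand\1{\mathds{1}}
\renewcommand\leq{\leqslant}
\renewcommand\geq{\geqslant}
\newcommand{\ft}[1]{\widehat{#1}}
\newcommand{\dotprod}[2]{\langle #1 , #2 \rangle}
\newcommand{\mes}{\operatorname{mes}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}

\begin{document}

\title[Periodicity of Gabor orthonormal bases]
{A short proof of periodicity for Gabor orthonormal bases on the line}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Debernardi Pinos and Lev proved that the time and frequency shift sets of a
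Gabor orthonormal basis in $L^2(\mathbb{R})$ are periodic whenever the window
has compact support. We give a short proof which uses only textbook Fourier
analysis and treats both sets by a single argument. The support plays no role
in this argument, so the result holds for every window. It also follows that
every tiling of the line by translates of a set of finite measure is periodic.
\end{abstract}

\maketitle


\section{Introduction}

\subsection{}
Given $g \in L^2(\R)$ and countable sets $T, S \subset \R$, consider the
\emph{Gabor system}
\[
\G(g,T,S) := \{ g_{t,s} : t \in T,\ s \in S \}, \qquad
g_{t,s}(y) := g(y-t)\, e^{2\pi i s y}.
\]
We are interested in the restrictions imposed on $T$ and $S$ by the
requirement that this system be an orthonormal basis.

The known results on periodicity concern compactly supported windows $g$. For
such windows, Liu and Wang \cite{LW03} deduced the periodicity of $T$ from
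that of $S$, and Debernardi Pinos and Lev \cite[Theorem 1.1]{DL22} proved that
both sets are always periodic. (For recent work on compactly supported windows
and lattices of time-frequency shifts, see \cite{Lie26}.) The purpose of this
note is to give a simple proof of the theorem of Debernardi Pinos and Lev. The
assumption on the support turns out to be unnecessary, and we prove the
following statement.

\begin{thm}
\label{thm:gabor}
Suppose that $g \in L^2(\R)$ and that $\G(g,T,S)$ is an orthonormal basis in
$L^2(\R)$. Then $T$ and $S$ are periodic: there are $a,b>0$ and finite sets
$T_0, S_0$ such that $T = a\Z + T_0$ and $S = b\Z + S_0$.
\end{thm}

The proof in \cite{DL22} first uses density theorems for Gabor bases and for
tilings to show that $|g|^2$ tiles with $T$ and that $|\ft{g}|^2$ tiles with
$S$. The two sets are then handled by different theories. For $T$ one applies
the structure theorem for tilings by a compactly supported function
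\cite{LM91}, \cite{KL96}, which rests on Cohen's idempotent theorem. For $S$
one obtains finite local complexity from analyticity, and applies the
periodicity theorem of \cite{IK13}, \cite{KL16}, which rests on a compactness
argument and the F.~and M.~Riesz theorem. None of these results is used below.

\subsection{}
We work with a different tiling function, one that is \emph{close to $1$ near
the origin}. Parseval's identity provides such a function at once, for $T$ and
for $S$ alike, and this property forces periodicity.

\begin{thm}
\label{thm:tiling}
Let $\varphi \in L^1(\R)$ be nonnegative, with $\varphi \geq 5/6$ in a
neighborhood of the origin. If a countable set $\Lam \subset \R$ satisfies
\begin{equation}
\label{eq:tile}
\sum_{\lam \in \Lam} \varphi(x-\lam) = 1, \qquad
\sum_{\lam \in \Lam} \varphi(\lam-x) \leq 1 \qquad \text{a.e.,}
\end{equation}
then $\Lam = a\Z + \Lam_0$ for some $a>0$ and some finite set $\Lam_0$.
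\end{thm}

For even $\varphi$ the second condition in \eqref{eq:tile} is redundant. The
lower bound near the origin cannot be omitted, as the non-periodic tiling
constructed in \cite{KL16} shows.

By the pigeonhole principle, $\Lam$ nearly coincides with one of its
translates on a long interval. One $L^2$ estimate will show that the two sets
must then coincide everywhere. Besides Plancherel's theorem, the only tools
are the Paley--Wiener theorem and Wiener's theorem on the equation
$u * \varphi = 0$.

Several ingredients have earlier sources. Parseval's identity is read as a
tiling condition in \cite{GLW15} and \cite{DL22}. Wiener's theorem is applied
to tilings in \cite[Section 4]{KL16}. A signed sum of indicators of intervals,
as in \eqref{eq:signed} below, appears in Kargaev's construction, see
\cite[Section 2]{KL16}. The weight in Lemma~\ref{lem:weight} is the Fourier
transform of Kaiser's window \cite{Kai74}. The plan of finding a repeated
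block and propagating it is that of \cite{Sze22}, \cite{New77} and, closest to
our setting, \cite{IK13}. In those works the repetition is exact. The new
point here is that an approximate repetition suffices, which is why finite
local complexity and compact support are not needed.

Section~\ref{sec:gabor} reduces Theorem~\ref{thm:gabor} to
Theorem~\ref{thm:tiling}, which is proved in Section~\ref{sec:period}. In
Section~\ref{sec:appl} we use the latter theorem to answer a question from
\cite{KL16}.


\section{From Gabor orthonormal bases to tilings}
\label{sec:gabor}

\begin{proof}[Proof of Theorem~\ref{thm:gabor}, assuming Theorem~\ref{thm:tiling}]
Put $A(x,\xi) := |\dotprod{g_{x,\xi}}{g}|^2$. This function is continuous,
$A(0,0)=1$, and $\iint A = 1$ by Plancherel's theorem in the variable $\xi$.
Moreover
\[
|\dotprod{g_{x,\xi}}{g_{t,s}}|^2 = A(x-t,\xi-s).
\]
Thus orthogonality of $\G(g,T,S)$ means that $A$ vanishes at the nonzero
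points of $(T-T)\times(S-S)$. This set does not change if $T$ or $S$ is
reflected, so all four systems $\G(g,\pm T,\pm S)$ are orthonormal. Parseval's
identity and Bessel's inequality, applied to $g_{x,\xi}$, give
\begin{equation}
\label{eq:parseval}
\sum_{t \in T}\sum_{s \in S} A(x-t,\xi-s) = 1, \qquad
\sum_{t \in T}\sum_{s \in S} A(x \pm t,\xi \pm s) \leq 1
\end{equation}
for all $x,\xi$ and any choice of the two signs.

Choose $r>0$ such that $A \geq 5/6$ on $[-r,r]^2$. By orthogonality, distinct
points of $S$ are more than $r$ apart. Fix $s_0 \in S$ and define
\[
\varphi(x) := \frac{1}{r} \int_{s_0}^{s_0+r} \sum_{s \in S} A(x,\xi-s)\, d\xi .
\]
The intervals $[s_0,s_0+r]-s$, $s \in S$, are disjoint, so
$\int \varphi \leq 1/r$. The term $s=s_0$ shows that $\varphi \geq 5/6$ on
$[-r,r]$. Averaging \eqref{eq:parseval} over $\xi$ yields \eqref{eq:tile} with
$\Lam = T$, so $T$ is periodic by Theorem~\ref{thm:tiling}. The same argument,
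with the two variables of $A$ interchanged, applies to $S$.
\end{proof}


\section{From tilings to periodicity}
\label{sec:period}

\subsection{}
Let $\varphi$ and $\Lam$ be as in Theorem~\ref{thm:tiling}. After a dilation
we may assume that $\int \varphi = 1$. Fix $\delta>0$ such that
$\varphi \geq 5/6$ on $[-4\delta,4\delta]$. By \eqref{eq:tile}, distinct
points of $\Lam$ are at least $8\delta$ apart.

We write $\|\cdot\|$ for the norm in $L^2(\R)$, and
$\ft{f}(\xi) = \int f(x) e^{-2\pi i \xi x}dx$. The \emph{spectrum} of a
function is the support of its distributional Fourier transform. The closed
set $Z := \{\xi : \ft{\varphi}(\xi) = 0\}$ does not contain the origin. We use
the following classical fact, see \cite[Theorem 9.3]{Rud91}.

\begin{thm}[Wiener]
\label{thm:wiener}
If $\varphi \in L^1(\R)$, $u \in L^\infty(\R)$ and $u * \varphi = 0$, then
$\ft{\varphi}$ vanishes on the spectrum of $u$.
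\end{thm}

It will be applied to the bounded functions
\[
u_\tau(x) := \#(\Lam \cap (x,x+\tau]) - \tau, \qquad \tau>0.
\]

\begin{lem}
\label{lem:count}
We have $u_\tau * \varphi = 0$ and $|u_\tau| \leq M$, where $M$ does not
depend on $\tau$.
\end{lem}

\begin{proof}
By \eqref{eq:tile},
\[
(u_\tau * \varphi)(x)
= \int_0^\tau \sum_{\lam \in \Lam} \varphi(x+z-\lam)\,dz - \tau = 0 .
\]
Fix a Schwartz function $\rho$ with $\int \rho = 1$ whose spectrum is compact
and disjoint from $Z$. Then $u_\tau * \rho = 0$ by Theorem~\ref{thm:wiener}.
The separation of $\Lam$ gives
$|u_\tau(x) - u_\tau(x-y)| \leq 1 + |y|/\delta$, and so
\[
|u_\tau(x)| = \Big| \int (u_\tau(x) - u_\tau(x-y))\, \rho(y)\,dy \Big|
\leq \int (1+|y|/\delta)\,|\rho(y)|\,dy =: M. \qedhere
\]
\end{proof}

\subsection{}
To localize to an interval without much enlarging the spectrum, we use the
following weight.

\begin{lem}
\label{lem:weight}
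Fix $\eta>0$. For each bounded interval $I$ there is a real $w \in L^2(\R)$
with spectrum in $[-\eta,\eta]$, such that $w \geq 1$ on $I$ and
$\|w \1_{\R \setminus I}\| \leq \varepsilon(|I|)$. Here $\varepsilon(\ell)$
depends only on $\eta$ and $\ell$, and decreases to $0$ as $\ell \to \infty$.
\end{lem}

\begin{proof}
We may suppose that $I=[-R,R]$. Take
\[
w(x) := \frac{\sin\big(2\pi\eta\sqrt{x^2-R^2}\,\big)}{2\pi\eta\sqrt{x^2-R^2}} .
\]
On $I$ its values have the form $(\sinh t)/t \geq 1$. Outside $I$,
\[
\int_{|x|>R} w(x)^2\,dx \leq
2\int_0^\infty \min\Big\{1, \frac{1}{(2\pi\eta)^2\, y(y+2R)}\Big\}\,dy,
\]
which is finite and decreases to $0$ as $R \to \infty$. Since
$(\sin \zeta)/\zeta$ is an even entire function, $w$ is entire, and
$|w(z)| \leq e^{2\pi\eta(|z|+R)}$. By the Paley--Wiener theorem
\cite[Theorem 19.3]{Rud87}, its spectrum lies in $[-\eta,\eta]$.
\end{proof}

The next lemma is the heart of the proof. Write
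$B_\lam := [\lam-\delta,\lam+\delta]$.

\begin{lem}
\label{lem:key}
Let $u$ be a real function with $|u| \leq M$ and $u * \varphi = 0$, and let
$I$ be a bounded interval. Suppose that $u\1_I$ vanishes outside the intervals
$B_\lam$, $\lam \in \Lam$, and does not change sign on any one of them. Then
\[
\int_{I \cap B_\lam} |u| \leq \theta(|I|), \qquad \lam \in \Lam,
\]
where the function $\theta$ depends only on $\varphi,\delta,M$ and decreases
to $0$ at infinity.
\end{lem}

\begin{proof}
As $\ft{\varphi}$ is uniformly continuous, we can fix $\eta>0$ such that
$|\ft{\varphi}| \leq \delta/2$ on $Z+[-\eta,\eta]$. Take $w$ from
Lemma~\ref{lem:weight} and put
\[
F := (uw\1_I) * \1_{[-\delta,\delta]}, \qquad
H := (uw\1_{\R \setminus I}) * \1_{[-\delta,\delta]} .
\]
By Theorem~\ref{thm:wiener} the spectrum of $uw$, and hence that of $F+H$,
lies in $Z+[-\eta,\eta]$. Plancherel's theorem gives
\begin{equation}
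\label{eq:upper}
\|(F+H) * \varphi\| \leq \tfrac{\delta}{2}\, \|F+H\| .
\end{equation}
On the other hand, we claim that
\begin{equation}
\label{eq:lower}
\|F * \varphi\| \geq \delta\, \|F\| .
\end{equation}

Indeed, $F$ is supported on the disjoint intervals
$J_\lam := [\lam-2\delta,\lam+2\delta]$, and does not change sign on any one
of them. With $m_\lam := \int_{I \cap B_\lam} |u|w$, we have
$|F| \leq m_\lam$ on $J_\lam$ and $\int_{J_\lam} |F| = 2\delta m_\lam$. Expand
\[
\dotprod{F * \varphi}{F} = \sum_{\lam,\mu \in \Lam}
\int_{J_\lam}\int_{J_\mu} \varphi(x-y)F(x)F(y)\,dy\,dx .
\]
The terms with $\lam=\mu$ contribute at least
$\frac56 \sum (2\delta m_\lam)^2 \geq \frac53 \delta \|F\|^2$. For
$x \in J_\lam$ and either sign,
\[
\sum_{\mu \neq \lam} \int_{J_\mu} \varphi(\pm(x-y))\,dy
= \int_{-2\delta}^{2\delta} \sum_{\mu \neq \lam} \varphi(\pm(x-z-\mu))\,dz
\leq \tfrac16 \cdot 4\delta,
\]
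because the full sum over $\mu$ is at most $1$ by \eqref{eq:tile}, and the
omitted term is at least $5/6$. Since
$|F(x)F(y)| \leq \frac12(F(x)^2+F(y)^2)$, the terms with $\lam \neq \mu$
therefore contribute at most $\frac23 \delta\|F\|^2$ in absolute value. Hence
$\dotprod{F * \varphi}{F} \geq \delta\|F\|^2$, which implies
\eqref{eq:lower}.

Combining \eqref{eq:upper}, \eqref{eq:lower} and $\|H * \varphi\| \leq \|H\|$,
we get $\|F\| \leq (1+2/\delta)\|H\|$. Also
$\|H\| \leq 2\delta M \varepsilon(|I|)$. Using $w \geq 1$ on $I$ and the
Cauchy--Schwarz inequality, we conclude that
\[
\int_{I \cap B_\lam} |u| \leq m_\lam = \frac{1}{2\delta}\int_{J_\lam}|F|
\leq \frac{\|F\|}{\sqrt{\delta}}
\leq \frac{(2\delta+4)M}{\sqrt{\delta}}\, \varepsilon(|I|) =: \theta(|I|).
\qedhere
\]
\end{proof}

\subsection{}
It remains to compare $\Lam$ with its integer translates.

\begin{proof}[Proof of Theorem~\ref{thm:tiling}]
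By Lemma~\ref{lem:count}, we can list $\Lam$ as an increasing sequence
$\lam_n = n + a_n$, $n \in \Z$, with $\{a_n\}$ bounded. For a positive integer
$p$, the set $\Lam' := \Lam - p$ consists of the points
$\lam'_n := \lam_{n+p} - p$, and
\begin{equation}
\label{eq:signed}
u_p = \sum_{n \in \Z} \big(\1_{[\lam'_n,\infty)} - \1_{[\lam_n,\infty)}\big).
\end{equation}
(Both sides equal $l-i$ on $[\lam_i,\lam_{i+1}) \cap [\lam'_l,\lam'_{l+1})$.)
Up to sign, the $n$-th term is the indicator of the interval between $\lam_n$
and $\lam'_n$, which has length $d_n := |a_{n+p}-a_n|$.

We claim that if $j<k$ and $d_n<\delta$ for $j \leq n < k$, then
\begin{equation}
\label{eq:step}
\min\{d_n,\delta\} \leq \theta((k-j)\delta), \qquad j \leq n \leq k .
\end{equation}
Lemma~\ref{lem:key} holds for $\Lam'$ as well as for $\Lam$, with the same
$\theta$, so by symmetry we may assume that $\lam_k \leq \lam'_k$. Let
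$I := [\lam_j-\delta,\lam_k+\delta]$, so that $|I| \geq (k-j)\delta$. Since
both sequences are $8\delta$-separated, the terms in \eqref{eq:signed} with
$n<j$ or $n>k$ vanish on $I$. For $j \leq n \leq k$, the restriction of the
$n$-th term to $I$ is, up to sign, the indicator of a subinterval of
$B_{\lam_n}$ of length $\min\{d_n,\delta\}$. Thus Lemma~\ref{lem:key} applies
to $u_p$ and gives \eqref{eq:step}.

Now fix a positive integer $L$ with $\theta(L\delta)<\delta$. As $j$ runs
through $\Z$, the vector $(\lfloor a_n/\delta \rfloor)_{j \leq n < j+L}$ takes
only a finite number $Q$ of values, so it repeats among any $Q+1$ consecutive
values of $j$. Consequently there is $p \in \{1,\dots,Q\}$ such that
\[
d_n = |a_{n+p}-a_n| < \delta, \qquad j \leq n < j+L,
\]
for infinitely many negative $j$. For each such $j$, applying \eqref{eq:step}
successively with $n=k=j+L,\ j+L+1,\dots$ shows that $d_n<\delta$ for all
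$n \geq j$. Letting $k \to \infty$ in \eqref{eq:step}, we then get $d_n=0$ for
all $n \geq j$. Hence $d_n=0$ for every $n \in \Z$, which means that
$\Lam = p\Z + \{\lam_1,\dots,\lam_p\}$.
\end{proof}


\section{Application to a question of Kolountzakis and Lev}
\label{sec:appl}

Tilings of the line by translates of a bounded measurable set are known to be
periodic \cite{LM91}, \cite{KL96}. Kolountzakis and Lev
\cite[Section 6.2]{KL16} asked whether an unbounded set of finite measure can
tile non-periodically. Theorem~\ref{thm:tiling} shows that it cannot. It also
removes the boundedness assumption from the theorem of Iosevich and
Kolountzakis \cite{IK13} on orthogonal bases of exponentials.

\begin{corollary}
Let $\Om \subset \R$ have positive and finite measure, and let
$\Lam \subset \R$ be countable. Suppose that either the sets $\Om+\lam$,
$\lam \in \Lam$, partition $\R$ up to measure zero, or the functions
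$e^{2\pi i \lam x}$, $\lam \in \Lam$, form an orthogonal basis in $L^2(\Om)$.
Then $\Lam$ is periodic.
\end{corollary}

\begin{proof}
In the two cases take, respectively,
\[
\varphi = \frac{\1_\Om * \1_{-\Om}}{\mes \Om}, \qquad
\varphi = \frac{|\ft{\1}_\Om|^2}{(\mes \Om)^2} .
\]
Each of these functions is nonnegative, even, integrable and continuous, and
equals $1$ at the origin. The identity $\sum \varphi(x-\lam)=1$ follows in the
first case by convolving $\sum \1_\Om(x-\lam)=1$ with $\1_{-\Om}$, and in the
second case from Parseval's identity for the function
$y \mapsto e^{2\pi i xy}$ in $L^2(\Om)$. So Theorem~\ref{thm:tiling} applies.
\end{proof}


\begin{thebibliography}{GLW15}

\bibitem[DL22]{DL22}
A. Debernardi Pinos, N. Lev,
Gabor orthonormal bases, tiling and periodicity.
Math. Ann. \textbf{384} (2022), 1461--1467; arXiv:2109.02240.

\bibitem[GLW15]{GLW15}
J.-P. Gabardo, C.-K. Lai, Y. Wang,
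Gabor orthonormal bases generated by the unit cubes.
J. Funct. Anal. \textbf{269} (2015), no. 5, 1515--1538.

\bibitem[IK13]{IK13}
A. Iosevich, M. N. Kolountzakis,
Periodicity of the spectrum in dimension one.
Anal. PDE \textbf{6} (2013), no. 4, 819--827.

\bibitem[Kai74]{Kai74}
J. F. Kaiser,
Nonrecursive digital filter design using the $I_0$-sinh window function.
Proc. IEEE Int. Symp. Circuits and Systems (1974), 20--23.

\bibitem[KL96]{KL96}
M. N. Kolountzakis, J. C. Lagarias,
Structure of tilings of the line by a function.
Duke Math. J. \textbf{82} (1996), no. 3, 653--678.

\bibitem[KL16]{KL16}
M. N. Kolountzakis, N. Lev,
On non-periodic tilings of the real line by a function.
Int. Math. Res. Not. IMRN 2016, no. 15, 4588--4601.

\bibitem[LM91]{LM91}
H. Leptin, D. M\"{u}ller,
Uniform partitions of unity on locally compact groups.
Adv. Math. \textbf{90} (1991), 1--14.

\bibitem[Lie26]{Lie26}
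L. Liehr,
Compactly supported Gabor orthonormal bases.
Preprint (2026), arXiv:2605.29984.

\bibitem[LW03]{LW03}
Y. Liu, Y. Wang,
The uniformity of non-uniform Gabor bases.
Adv. Comput. Math. \textbf{18} (2003), no. 2--4, 345--355.

\bibitem[New77]{New77}
D. J. Newman,
Tesselation of integers.
J. Number Theory \textbf{9} (1977), 107--111.

\bibitem[Rud87]{Rud87}
W. Rudin,
Real and complex analysis, third edition.
McGraw-Hill, 1987.

\bibitem[Rud91]{Rud91}
W. Rudin,
Functional analysis, second edition.
McGraw-Hill, 1991.

\bibitem[Sze22]{Sze22}
G. Szeg\H{o},
\"{U}ber Potenzreihen mit endlich vielen verschiedenen Koeffizienten.
Sitzungsber. Preuss. Akad. Wiss. (1922), 88--91.

\end{thebibliography}
\end{document}
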